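# Every successor cardinal can be measurable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Relative to a Vopěnka cardinal, it is consistent with ZF that every successor cardinal is measurable. In our model every uncountable limit cardinal is singular, and Fodor's lemma fails at every regular uncountable cardinal. The main new tool is an amalgamation property of non-normal measures. It allows us to build a measure on κ generically while collapsing cardinals to κ.

## 1. Introduction

Cardinals are well-ordered, and a successor cardinal is one of the form $\aleph_{\alpha+1}$. A *measure* on an infinite cardinal κ is a nonprincipal ultrafilter on κ that is closed under intersections of sequences of length less than κ. An uncountable cardinal is *measurable* if it carries a measure. ZF proves that measurable cardinals are regular.

### Previous results

Without the axiom of choice, a successor cardinal can be measurable. Jech [13] and, independently, Takeuti proved this for $\aleph_1$. Solovay showed that AD makes $\aleph_1$ and $\aleph_2$ measurable. Three consecutive measurable cardinals were also obtained from determinacy; see Apter, Jackson and Löwe [3].

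Among global results, Apter obtained a model in which every successor cardinal is Ramsey [1]. He also obtained one in which every regular uncountable cardinal is measurable, but there $\aleph_1$ is the only such cardinal [2].

The strongest previous result on consecutive measurable cardinals is due to Goldberg and Sargsyan [10]. Answering a question of Henle, Mathias and Woodin, they obtained infinitely many consecutive measurable cardinals from a Woodin limit of Woodin cardinals. They show that in a minimal Nairian model $\Theta(V_\alpha)$ is measurable for every infinite α, where $\Theta(X)$ is the supremum of the ordinals onto which $X$ maps. These cardinals come in infinite consecutive runs. The runs are not known to continue through the double successor of a singular cardinal of countable cofinality. Moreover, that model satisfies AD, so $\aleph_3$ is singular in it.

Our starting point is a different line of work. Bilinsky and Gitik [4] constructed a measurable cardinal with no normal measure. Karagila [15] then made Fodor's lemma fail at all regular uncountable cardinals, without making any of them measurable. We show that once normality is given up, all successor cardinals can be made measurable together.

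### The new result

**Main Theorem.** *If ZFC + "there is a Vopěnka cardinal" is consistent, then so is ZF together with the following statements.*

1. *Every successor cardinal is measurable.*
2. *Every uncountable limit cardinal is singular.*
3. *On every regular uncountable cardinal there is a regressive function all of whose fibres are nonstationary. In particular, no uncountable cardinal carries a normal measure.*

Thus "successor", "regular" and "measurable" coincide for the uncountable cardinals of this model.

### The idea

To make a measurable cardinal λ the successor of κ, one collapses each α < λ to κ. This adds subsets of κ, and the usual symmetric collapse has too many automorphisms for any measure on κ to be symmetric.

We instead make the measure part of the generic object. A condition specifies finitely many collapses and a name for a measure in the extension by their product. Two such names can be amalgamated over their common part (Lemma 3.1). It follows that adding the measure creates no sets of ordinals beyond those added by finitely many collapses, and the measure decides all of those.

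Successors of singular cardinals require a preliminary step, using supercompact Radin forcing [6, 16]. Its use for this purpose goes back to Gitik [7] and Apter [1], and our symmetry argument is related to those in [9, 12]. We need a specific form of this step and prove it in full in Section 5. The forcing that destroys Fodor's lemma is a variant of Karagila's [15].

### Conventions and quoted results

Stronger conditions are smaller. The terms κ-directed closed and κ-distributive refer to families of size less than κ. We use the basic theory of forcing and symmetric extensions over models of ZF [11].

Let FE(κ) say that every proper κ-complete filter on κ extends to a κ-complete ultrafilter. In ZFC it holds for ω and for supercompact κ.

We quote three results of ZFC.

**Fact A** (Laver [17]). If κ is supercompact and τ < κ, there is a τ-directed closed forcing of size κ after which κ is supercompact and remains so after every κ-directed closed forcing.

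**Fact B** (Brooke-Taylor [5]). Let Λ be a Vopěnka cardinal. Consider an Easton support iteration of length Λ whose iterands have size less than Λ and, for each γ < Λ, are eventually γ-directed closed. This iteration preserves that Λ is Vopěnka.

**Fact C** (Perlmutter [18]). If Λ is Vopěnka and $f:\Lambda\to\Lambda$, then there are Ω < Λ closed under $f$ and an elementary $j:V\to M$ with critical point Ω such that $M$ is closed under sequences of length $j(f)(\Omega)$.

We also use that if Λ is Vopěnka, then $V_\Lambda$ satisfies "there is a proper class of supercompact cardinals" [14, §24].

## 2. Two preparations

Suppose that $c_\kappa:\kappa\to\kappa$ is regressive. Define posets $\mathbb Q^\kappa_\alpha$ as follows, each ordered by end-extension.

- For α < κ, $\mathbb Q^\kappa_\alpha$ consists of the closed bounded subsets of κ disjoint from $c_\kappa^{-1}\{\alpha\}$.
- For α ≥ κ, $\mathbb Q^\kappa_\alpha=\mathrm{Col}(\kappa,\alpha)={}^{<\kappa}\alpha$.

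**Proposition 2.1.** *Let Λ be Vopěnka. In some forcing extension Λ is still Vopěnka, and there are an unbounded set $K\subseteq\Lambda$ of inaccessible cardinals and regressive functions $c_\kappa$ such that for each $\kappa\in K$:*

$(*)_\kappa$ *Every finite product of posets $\mathbb Q^\kappa_\alpha$ with α < Λ is κ-distributive and forces FE(κ). Repetitions and the empty product are allowed.*

*Moreover, for α < κ the poset $\mathbb Q^\kappa_\alpha$ adds a club of κ disjoint from $c_\kappa^{-1}\{\alpha\}$.*

*Proof.* Choose an unbounded set $K\subseteq\Lambda$ of cardinals supercompact in $V_\Lambda$ such that, for $\kappa\in K$,
$$\tau_\kappa=\sup((K\cap\kappa)\cup\{\omega\})<\kappa.$$
We force with an Easton support iteration of length Λ that is trivial outside $K$.

The iteration below $\kappa\in K$ is equivalent to a forcing of size less than κ, so κ is still supercompact in the $V_\Lambda$ of that extension. At stage κ we first force with a $\tau_\kappa^+$-directed closed Laver preparation for κ. We then add $c_\kappa$ by the poset $\mathbb C$ of regressive functions whose domain is an ordinal below κ. By Fact B, Λ remains Vopěnka.

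Fix $\kappa\in K$. Let $V'$ be the model just after its Laver preparation. Let $\mathbb T\in V'[c_\kappa]$ be the rest of the iteration, which is κ-directed closed. Write a given finite product as $\mathbb E\times\mathbb D$. Here $\mathbb E=\prod_{l<m}\mathbb Q^\kappa_{\alpha_l}$ with all $\alpha_l<\kappa$, and $\mathbb D$ is a product of collapses. Neither poset is changed by $\mathbb T$.

Fix β < κ above all the $\alpha_l$. The forcing $\mathbb C*\dot{\mathbb E}$ has a dense set of conditions $(c,e_0,\dots,e_{m-1})$ such that, for some γ > β, $\operatorname{dom}c=\gamma+1$ and every $e_l$ has maximum γ. A directed subset of this dense set is a chain. Suppose such a chain has size less than κ and no strongest member. Take its union, put $c(\gamma)=\beta$ at the limit ordinal γ reached, and add γ to every $e_l$. This gives a lower bound. So the dense set is κ-directed closed. It also shows that each factor of $\mathbb E$ adds a club.

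In particular $\mathbb E$ adds no sequences of ordinals of length less than κ, so $\mathbb T\times\mathbb D$ stays κ-directed closed after forcing with it. Hence
$$\mathbb C*(\dot{\mathbb E}\times\dot{\mathbb T}\times\mathbb D)$$
is equivalent to a κ-directed closed forcing over $V'$. Therefore $\mathbb E\times\mathbb D$ is κ-distributive in the final model.

The same argument applies when $\mathbb T$ is cut off at a stage below Λ. Over each such intermediate model, Laver indestructibility shows that $\mathbb E\times\mathbb D$ forces κ to be supercompact in $V_\Lambda$, and hence forces FE(κ). That $\mathbb E\times\mathbb D$ forces FE(κ) depends only on a rank initial segment below Λ. A sufficiently late tail of the iteration does not change that segment. This proves $(*)_\kappa$, and also shows that κ remains inaccessible. ∎

**From now on $V$ is the model given by Proposition 2.1**, and $V_\gamma$ always denotes a rank initial segment of this model. Let $\mathbb Q^\omega_\alpha$ be trivial for finite α, and let it be $\mathrm{Col}(\omega,\alpha)$ otherwise. Then $(*)_\omega$ holds too.

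The second preparation is proved in Section 5.

**Proposition 2.2.** *There are an inaccessible Ω < Λ, a generic extension $V[G]$, an inner model $W\subseteq V[G]$ of ZF with $V_{\Omega+1}\subseteq W$, an ordinal δ ≤ Ω, and an increasing sequence $\langle\kappa_i:i<\delta\rangle\in W$ cofinal in δ, such that $\kappa_0=\omega$, $\kappa_i\in K$ for $i>0$, and the following hold.*

- **(W1)** *In $W$, δ is regular, and for every set $Y$ of rank less than δ there is $i<\delta$ such that $Y$ does not map onto $\kappa_i$.*
- **(W2)** *For limit $i<\delta$, the ordinal $\mu_i=\sup_{k<i}\kappa_k$ is less than $\kappa_i$. In $W$ it is singular, and every ordinal below $\kappa_i$ has cardinality at most $\mu_i$.*
- **(W3)** *Every subset of $V_{\kappa_{i+1}}$ that belongs to $W$ lies in some $V[h]\subseteq V[G]$, where $h$ is $V$-generic for a poset of size less than $\kappa_i$ in $V$.*

By (W3), every $\kappa_i$ is a cardinal in $W$. Note also that $W$ contains a well-ordering of $V_\Omega$ belonging to $V$. We fix one.

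## 3. Adding the measures

This section does not use (W1) or (W2). A reader interested only in making all the $\aleph_n$ measurable may take $W=V$ and any increasing ω-sequence from $K$.

### 3.1 Amalgamation

Put $I_i=\{i\}\times\kappa_{i+1}\times\omega$, $I_{<k}=\bigcup_{i<k}I_i$ and $I=I_{<\delta}$. To the index $(i,\alpha,n)$ attach the poset $\mathbb Q^{\kappa_i}_\alpha$. For finite $a\subseteq I$, let $\mathbb Q_a\in V$ be the product of the attached posets.

We omit trivial coordinates from conditions. Thus if $a\subseteq b$, then $\mathbb Q_a\subseteq\mathbb Q_b$, and every $\mathbb Q_a$-name is a $\mathbb Q_b$-name. If $a\subseteq I_{<i}$, then $\mathbb Q_a\in V_{\kappa_i}$.

Let $U_i$ be the least measure on $\kappa_i$ in $V$. An *$i$-approximation* is a pair $(a,\dot U)$ such that:

- $a\subseteq I_i$ is finite;
- $\dot U\in V_{\kappa_{i+1}}$ is a $\mathbb Q_a$-name;
- over $V$, $\mathbb Q_a$ forces that $\dot U$ is a measure on $\kappa_i$ containing $U_i$.

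We say that $(b,\dot U')$ *extends* $(a,\dot U)$ if $a\subseteq b$ and $\mathbb Q_b$ forces $\dot U\subseteq\dot U'$ over $V$. Every $i$-approximation extends $(\emptyset,\check U_i)$.

**Lemma 3.1 (Amalgamation).** *Suppose that the $i$-approximations $(b_1,\dot U^1)$ and $(b_2,\dot U^2)$ extend $(a,\dot U)$, and that $b_1\cap b_2=a$. Then for every finite $d$ with $b_1\cup b_2\subseteq d\subseteq I_i$, they have a common extension of the form $(d,\dot U')$.*

*Proof.* Write $\kappa=\kappa_i$. Let $g_d$ be $\mathbb Q_d$-generic over $V$, with restrictions $g_a,g_{b_1},g_{b_2}$. Let $U,U^1,U^2$ be the values of the three names.

We claim that every member of $U^1$ meets every member of $U^2$. Otherwise, working in $V[g_a]$, there are conditions $q_l\in\mathbb Q_{b_l\setminus a}$ and $\mathbb Q_{b_l\setminus a}$-names $\dot X_l$, for $l=1,2$, such that
$$q_l\Vdash\dot X_l\in\dot U^l\qquad\text{and}\qquad(q_1,q_2)\Vdash\dot X_1\cap\dot X_2=\emptyset.$$
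In $V[g_a]$ define
$$X_l^*=\{\xi<\kappa:\text{some }q\le q_l\text{ forces }\xi\in\dot X_l\}.$$
The condition $q_l$ forces both $\dot X_l\subseteq X_l^*$ and $U\subseteq\dot U^l$. As $U$ is an ultrafilter in $V[g_a]$, it follows that $X_l^*\in U$. Choose $\xi\in X_1^*\cap X_2^*$. Extending $q_1$ and $q_2$ separately, we can force $\xi\in\dot X_1\cap\dot X_2$. This contradiction proves the claim.

By $(*)_\kappa$, the model $V[g_d]$ has no new sequences of ordinals of length less than κ. So every sequence of fewer than κ members of $U^l$ that lies in $V[g_d]$ already lies in $V[g_{b_l}]$, and its intersection is in $U^l$. Hence $U^1\cup U^2$ generates a proper κ-complete filter in $V[g_d]$. By FE(κ), this filter extends to a κ-complete ultrafilter. That ultrafilter is nonprincipal because it contains $U_i$.

The maximal principle gives a name $\dot U'$ for such a measure. Since $\kappa_{i+1}$ is inaccessible, the name can be taken in $V_{\kappa_{i+1}}$. ∎

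Taking $b_1=b_2=a$ shows that an approximation can be extended to any larger finite subset of $I_i$.

### 3.2 The symmetric extension

Let $\mathbb S_i$ consist of the triples $(a,\dot U,p)$, where $(a,\dot U)$ is an $i$-approximation and $p\in\mathbb Q_a$. Put $(b,\dot U',q)\le(a,\dot U,p)$ if $(b,\dot U')$ extends $(a,\dot U)$ and $q\le p$. The triple $(\emptyset,\check U_i,\emptyset)$ is a greatest element of this preorder.

Let $\mathbb S$ be the finite support product of the $\mathbb S_i$. Its conditions are finite partial functions on δ, with a missing coordinate read as the greatest element. We have $\mathbb S\in W$, because the forcing statements in its definition can be evaluated in $V_\Omega$. For $k<\delta$ there is a factorization $\mathbb S=\mathbb S_{<k}\times\mathbb S_{\ge k}$, with $\mathbb S_{<k}\subseteq V_{\kappa_k}$.

For $s\in\mathbb S$ write
$$s(i)=(a^s_i,\dot U^s_i,p^s_i),\qquad a^s=\bigcup_i a^s_i,\qquad p^s=\bigcup_i p^s_i.$$
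If $q\le p^s$ in $\mathbb Q_{a^s}$, let $s[q]$ be the result of replacing $p^s$ by $q$ and keeping the approximations.

Let Γ be the group of permutations of $I$ that move finitely many points and change only the last coordinate. Each $\pi\in\Gamma$ induces isomorphisms $\mathbb Q_a\to\mathbb Q_{\pi[a]}$. It therefore acts on approximations, and acts as an automorphism of $\mathbb S$. If π fixes $a^s$ pointwise, then $\pi s=s$.

The pointwise stabilizers $\mathrm{fix}(e)$ of finite sets $e\subseteq I$ generate a normal filter of subgroups of Γ. A name fixed by $\mathrm{fix}(e)$ is said to have *support* $e$.

Let $H$ be $\mathbb S$-generic over $V[G]$, and let $N$ be the resulting symmetric extension **of $W$**. Thus $W\subseteq N\subseteq W[H]$ and $N\models\mathrm{ZF}$. The model for the Main Theorem will be the rank initial segment $N_\delta$.

For finite $a\subseteq I$ put
$$g_a=\{q\in\mathbb Q_a:p^s\le q\text{ for some }s\in H\}.$$
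The conditions $s$ with $a\subseteq a^s$ are dense, and $p^s$ can be strengthened freely within $\mathbb Q_{a^s}$. Hence $g_a$ is $\mathbb Q_a$-generic over $V[G]$. Its canonical name has support $a$, so $W[g_a]\subseteq N$. Note also that if $s\in H$, $q\in g_{a^s}$ and $q\le p^s$, then $s[q]\in H$.

**Lemma 3.2.** *If $B\in N$ and $B\subseteq Y\in W$, then $B\in W[g_a]$ for some finite $a\subseteq I$.*

*Proof.* Let $\dot B$ be a hereditarily symmetric name for $B$. Choose $s\in H$ such that $a=a^s$ is a support of $\dot B$. We claim that if $t\le s$ forces $\check y\in\dot B$, then so does $t'=s[p^t\restriction a]$.

Otherwise, some $r\le t'$ forces $\check y\notin\dot B$. Choose $\pi\in\mathrm{fix}(a)$ with $\pi[a^r]\cap a^t=a$. Then $\pi r\le t'$, and $\pi r$ also forces $\check y\notin\dot B$.

At each of the finitely many relevant coordinates $i$, Lemma 3.1 amalgamates the approximations of $\pi r$ and $t$ over that of $s$. The conditions $p^{\pi r}$ and $p^t$ are compatible, since their domains overlap only inside $a$ and $p^{\pi r}\restriction a\le p^t\restriction a$. Thus $\pi r$ and $t$ are compatible, a contradiction.

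It follows that
$$B=\{y\in Y:\exists q\in g_a\ (q\le p^s\text{ and }s[q]\Vdash\check y\in\dot B)\},$$
and this set belongs to $W[g_a]$. ∎

### 3.3 Higher coordinates add no small sets

**Lemma 3.3.** *Let $b\subseteq I_i$ be finite. In $W$, suppose that $Y$ does not map onto $\kappa_i$, and that $\langle D_y:y\in Y\rangle$ is a family of dense open subsets of $\mathbb Q_b$. Then $\bigcap_{y\in Y}D_y$ is dense.*

*Proof.* First suppose that $Y$ is an ordinal below $\kappa_i$. By (W3), the family lies in an extension of $V$ by a poset $\mathbb B$ of size less than $\kappa_i$. Choose in $V$ a sequence of names $\dot D_y$ for its members, each forced to be dense open. For $y\in Y$ and $u\in\mathbb B$, the set
$$\{q\in\mathbb Q_b:\text{some }u'\le u\text{ forces }q\in\dot D_y\}$$
is dense open. By $(*)_{\kappa_i}$, the intersection of all these sets is dense open. It belongs to $V$ and is contained in every $D_y$.

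In particular, every dense open subset of $\mathbb Q_b$ in $W$ contains one in $V$. For general $Y$, let $E_y$ be the least dense open subset of $D_y$ in the fixed well-ordering of $V_\Omega$. In $W$, the set $\{E_y:y\in Y\}$ is a well-orderable image of $Y$. It can therefore be enumerated in length less than $\kappa_i$, and the first case applies. ∎

**Lemma 3.4.** *Suppose that $Y\in W$ does not map onto $\kappa_i$ in $W$. Then every $B\subseteq Y$ in $N$ belongs to $W[g_a]$ for some finite $a\subseteq I_{<i}$.*

*Proof.* By Lemma 3.2 and a finite descent, it suffices to prove the following. If $k\ge i$, the sets $a\subseteq I_{<k}$ and $b\subseteq I_k$ are finite, and $B\in W[g_a\times g_b]$, then $B\in W[g_a]$.

Let $\dot B\in W$ be a $\mathbb Q_a\times\mathbb Q_b$-name for $B$. For $y\in Y$ and $p\in\mathbb Q_a$, the set
$$D_{y,p}=\{q\in\mathbb Q_b:(p',q)\text{ decides }\check y\in\dot B\text{ for some }p'\le p\}$$
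is dense open. Neither $\mathbb Q_a$ nor $Y$ maps onto $\kappa_k$ in $W$. Two applications of Lemma 3.3 show that $\bigcap_y\bigcap_pD_{y,p}$ is dense. Take $q\in g_b$ in this intersection. Then
$$B=\{y\in Y:\exists p\in g_a\ (p,q)\Vdash\check y\in\dot B\}\in W[g_a].\qquad∎$$

### 3.4 Measurability

**Lemma 3.5.** *Every $\kappa_i$ carries a measure in $N$.*

*Proof.* Translate each $\mathbb Q_a$-name $\dot x$ into an $\mathbb S$-name by the recursion
$$\operatorname{tr}(\dot x)=\{(s,\operatorname{tr}(\dot y)):\exists q\ ((q,\dot y)\in\dot x\text{ and }p^s\le q)\}.$$
Then $\operatorname{tr}(\dot x)^H=\dot x^{g_a}$ and $\pi\operatorname{tr}(\dot x)=\operatorname{tr}(\pi\dot x)$. In particular, $\operatorname{tr}(\dot x)$ is hereditarily symmetric. The name $\{(s,\operatorname{tr}(\dot U^s_i)):s\in\mathbb S\}$ is fixed by all of Γ. Therefore $N$ contains the family
$$\{U^s_i:s\in H\},\qquad\text{where }U^s_i=(\dot U^s_i)^{g_{a^s_i}}.$$
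This family is directed under inclusion. Let $\mathcal U\in N$ be the filter on $\kappa_i$ generated by its union. It is proper and contains the complements of all singletons.

*Claim.* If $\gamma<\kappa_i$, then every $f:\kappa_i\to\gamma$ in $N$ is constant on a member of $\mathcal U$.

The set $\kappa_i\times\kappa_i$ does not map onto $\kappa_{i+1}$ in $W$. By Lemma 3.4, $f\in W[g_a\times g_b]$ for some finite $a\subseteq I_{<i}$ and $b\subseteq I_i$. Enlarging $b$, we may assume that $b=a^s_i$ for some $s\in H$.

The function $f$ has a $\mathbb Q_{a\cup b}$-name in $W$ that is a subset of $V_{\kappa_{i+1}}$. Take $h$ as in (W3) for this name. Since $g_{a\cup b}$ is generic over $V[h]$,
$$f\in V[h][g_a\times g_b]=V[g_b][h\times g_a].$$
So $f$ lies in an extension of $V[g_b]$ by a poset of size less than $\kappa_i$.

We now use the Lévy–Solovay argument in $V[g_b]$, where $U^s_i$ is a measure. Given a condition of the small poset, choose for each $\xi<\kappa_i$ an extension deciding the value of $f(\xi)$. By $\kappa_i$-completeness, one extension and one value are chosen for a set of ξ in $U^s_i$. By density, $f$ is constant on a member of $U^s_i$. This proves the claim.

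The case γ = 2 shows that $\mathcal U$ is an ultrafilter. Now let $\langle X_\eta:\eta<\gamma\rangle\in N$ be a sequence of members of $\mathcal U$, with $\gamma<\kappa_i$. Let $f(\xi)$ be the least η with $\xi\notin X_\eta$, or γ if there is none. The only value that $f$ can take constantly on a member of $\mathcal U$ is γ. Hence $\bigcap_{\eta<\gamma}X_\eta\in\mathcal U$. ∎

## 4. Proof of the Main Theorem

**Lemma 4.1.** $N_\delta\models\mathrm{ZF}$.

*Proof.* In $W$, define by recursion on γ < δ an ordinal $k_\gamma<\delta$ and a set $X_\gamma$ of $\mathbb S_{<k_\gamma}$-names. Start with $k_0=0$ and $X_0=\emptyset$, and take suprema and unions at limits. Let $k_{\gamma+1}$ be the least $k\ge k_\gamma$ such that $\mathbb S_{<k_\gamma}\times X_\gamma$ does not map onto $\kappa_k$, and put
$$X_{\gamma+1}=\mathcal P(\mathbb S_{<k_{\gamma+1}}\times X_\gamma).$$
By (W1) the recursion continues for all γ < δ, and each $X_\gamma$ has rank less than δ. The names in $X_\gamma$ need not be symmetric.

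We show by induction that
$$N_\gamma\subseteq\{\dot x^H:\dot x\in X_\gamma\}.\tag{4.1}$$
Only the successor step needs an argument. Let $y\subseteq N_\gamma$ have a hereditarily symmetric name $\dot y$ with support $e$, and write $k=k_\gamma$. Consider the name
$$\dot B=\{(t,(r,\dot x)^\vee):t\in\mathbb S_{\ge k},\ (r,\dot x)\in\mathbb S_{<k}\times X_\gamma,\ r\cup t\Vdash\dot x\in\dot y\}.$$
Every member of $\mathrm{fix}(e)$ is a product $\pi_0\pi_1$ of members of $\mathrm{fix}(e)$, where $\pi_0$ moves only points of $I_{<k}$ and $\pi_1$ moves none of them. The permutation $\pi_0$ fixes every element of $\dot B$. The permutation $\pi_1$ fixes every $r$ and $\dot x$ above, as well as $\dot y$, so it too fixes $\dot B$. Thus $B=\dot B^H\in N$.

By Lemma 3.4 and the choice of $k_{\gamma+1}$, the set $B$ belongs to $W[H\cap\mathbb S_{<k_{\gamma+1}}]$. By the induction hypothesis,
$$y=\{\dot x^H:\exists r\in H\ (r,\dot x)\in B\},$$
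so $y$ belongs to that model too. If $\dot y'$ is an $\mathbb S_{<k_{\gamma+1}}$-name for $y$, then
$$\{(r,\dot x)\in\mathbb S_{<k_{\gamma+1}}\times X_\gamma:r\Vdash\dot x\in\dot y'\}$$
is a name for $y$ in $X_{\gamma+1}$. This proves (4.1).

Next let $f:N_\gamma\to\delta$ belong to $N$, where γ < δ. Let $\dot f$ be a hereditarily symmetric name for it, and write $k=k_\gamma$. Let $B$ be the set of triples $(r,\dot x,\xi)\in\mathbb S_{<k}\times X_\gamma\times\delta$ such that for some $t\in H\cap\mathbb S_{\ge k}$,
$$r\cup t\Vdash\text{“}\dot f\text{ is a function and }(\dot x,\check\xi)\in\dot f\text{”}.$$
The same symmetry argument gives $B\in N$. The set $B$ is a partial function from $\mathbb S_{<k}\times X_\gamma$ to δ, and by (4.1) its range contains the range of $f$.

By Lemma 3.2, $B\in W[g_a]$ for some finite $a$. The values forced for a $\mathbb Q_a$-name of $B$ form the range of a partial function in $W$ on $\mathbb Q_a\times\mathbb S_{<k}\times X_\gamma$. By (W1), that range is bounded in δ. So $f$ is bounded.

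This gives Replacement in $N_\delta$. The other axioms hold because δ is a limit ordinal above ω. ∎

*Proof of the Main Theorem.* Work in $N$. By Lemma 3.5, each $\kappa_i$ is a regular cardinal, and it is measurable when $i>0$.

If $\kappa_i\le\alpha<\kappa_{i+1}$, the generic at the index $(i,\alpha,0)$ maps $\kappa_i$ onto α. Hence $\kappa_{i+1}=\kappa_i^+$. For limit $i$, (W2) shows that $\mu_i$ is a singular limit cardinal and that $\kappa_i=\mu_i^+$. So below δ the successor cardinals are exactly the $\kappa_i$ with $i>0$, and the uncountable limit cardinals are exactly the $\mu_i$. This proves (1) and (2) in $N_\delta$.

For (3), let $\kappa=\kappa_i$ with $i>0$. The regressive function $c_\kappa$ belongs to $N$. For each α < κ, the generic at $(i,\alpha,0)$ gives a club disjoint from $c_\kappa^{-1}\{\alpha\}$. So every fibre of $c_\kappa$ is nonstationary.

A normal measure on κ would contain one of these fibres. It would also contain every club $E$, since $\xi\mapsto\sup(E\cap\xi)$ is regressive off $E$ and has bounded fibres. So there is no normal measure on κ. ∎

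## 5. Proof of Proposition 2.2

### 5.1 A coherent sequence

Work in $V$. For ρ < Λ, let $\rho^*$ be the least element of $K$ above ρ. Apply Fact C to the function $\rho\mapsto2^{\rho^*}$, obtaining Ω and $j:V\to M$. Let λ be the value at Ω of $j(\rho\mapsto\rho^*)$. Then $\Omega<\lambda<j(\Omega)$, the model $M$ is closed under $2^\lambda$-sequences, and λ is inaccessible.

**Redefine $\Omega^*$ to be λ.** Let $Z$ consist of Ω and the inaccessible cardinals below Ω that are closed under $*$. For $\rho\in Z$ put
$$P_\rho=\{x\subseteq\rho^*:x\cap\rho\in Z\cap\rho\text{ and }\operatorname{otp}(x)=(x\cap\rho)^*\}.$$
For $x\in P_\rho$ write $\rho_x=x\cap\rho$, and let $e_x:\rho_x^*\to x$ be the increasing enumeration. Put $\rho_\emptyset=0$.

For $x\in P_\rho\cup\{\emptyset\}$ and $y\in P_\rho$, write $x\prec y$ if $x\subseteq y$ and $\rho_x<\rho_y$. In that case put $x/y=e_y^{-1}[x]$. For $A\subseteq P_\rho$ put
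$$A/y=\{x/y:x\in A,\ x\prec y\},\qquad A_{\succ y}=\{z\in A:y\prec z\}.$$
The map $x\mapsto x/y$ is a $\prec$-isomorphism from $\{x\in P_\rho:x\prec y\}$ onto $P_{\rho_y}$. For $x\prec y\prec z$ we have
$$(x/z)/(y/z)=x/y,\qquad(A/z)/(y/z)=A/y.\tag{5.1}$$

A *ρ-ultrafilter* is a normal fine ρ-complete ultrafilter on $[\rho^*]^{<\rho}$ that concentrates on $P_\rho$. We regard it as an ultrafilter on $P_\rho$. Let $U$ be one, let $j_U$ be its ultrapower embedding, and let $z=j_U[\rho^*]$. The $\prec$-predecessors of $z$ have size less than ρ. They are therefore exactly the sets $j_U(x)$ with $x\in P_\rho\cup\{\emptyset\}$, and
$$j_U(x)/z=x,\qquad j_U(A)/z=A.\tag{5.2}$$
Thus $y\mapsto A/y$ represents $A$. It also follows that $U$ is closed under the diagonal intersections $\{y:\forall x\prec y\ (y\in A_x)\}$.

A *coherent sequence* assigns to each $\rho\in Z$ a sequence $\vec U^\rho=\langle U^\rho_\zeta:\zeta<o(\rho)\rangle$ of ρ-ultrafilters such that $y\mapsto\vec U^{\rho_y}$ represents $\vec U^\rho\restriction\zeta$ in the ultrapower by $U^\rho_\zeta$. Put
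$$F_\rho=\{A\subseteq P_\rho:A\in U^\rho_\zeta\text{ for all }\zeta<o(\rho)\}.$$
In particular, $\emptyset\in F_\rho$ if and only if $o(\rho)=0$. By Łoś's theorem, for $\zeta<o(\rho)$,
$$(\forall\xi<\zeta)\ A\in U^\rho_\xi\quad\Longleftrightarrow\quad\{y:A/y\in F_{\rho_y}\}\in U^\rho_\zeta.\tag{5.3}$$

**Lemma 5.1.** *There is a coherent sequence with a repeat point, that is, a nonzero $\zeta<o(\Omega)$ such that $\bigcap_{\xi<\zeta}U^\Omega_\xi=F_\Omega$.*

*Proof.* Define $\vec U^\rho$ by recursion on $\rho\in Z\cap\Omega$. Append ρ-ultrafilters one at a time, subject to coherence, until none can be appended or the length reaches $(2^{\rho^*})^+$. Let $\vec U^\Omega$ be the value at Ω of $j(\rho\mapsto\vec U^\rho)$. By its closure, $M$ contains all Ω-ultrafilters and all functions $P_\Omega\to V_\Omega$. So coherence at Ω is absolute between $M$ and $V$.

Suppose that $o(\Omega)<(2^\lambda)^+$. Let $U$ be the Ω-ultrafilter derived from $j$ and $j[\lambda]$, and let $k:\mathrm{Ult}(V,U)\to M$ be the factor map. Let $\vec D$ be represented by $y\mapsto\vec U^{\rho_y}$, so that $k(\vec D)=\vec U^\Omega$.

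The map $k$ fixes all ordinals up to and including λ. It therefore fixes each subset of λ and the set $\mathcal P(\lambda)$. By the computation (5.2), it fixes each subset of $P_\Omega$. By elementarity, the ultrapower contains a surjection from $\mathcal P(\lambda)$ onto $\operatorname{length}(\vec D)+1$. Hence $k$ is the identity on that ordinal. It follows that $\vec D=\vec U^\Omega$. So $U$ can be appended to $\vec U^\Omega$ in $M$, contrary to the construction.

Thus $o(\Omega)=(2^\lambda)^+$. As $P_\Omega$ has at most $2^\lambda$ subsets, the decreasing sequence of filters $\bigcap_{\xi<\zeta}U^\Omega_\xi$ is eventually constant. ∎

Fix such a sequence.

### 5.2 Radin forcing

A *block* is a triple $(\rho,x,A)$ such that $\rho\in Z$, $x\in P_\rho\cup\{\emptyset\}$, $A\in F_\rho$, and $x\prec y$ for all $y\in A$. We call ρ its *top*, $\rho_x$ its *bottom*, and $x$ its *link*. A *segment* is a finite sequence of blocks in which the top of each block is the bottom of the next.

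An *extension* of the block $(\rho,x,A)$ is a segment
$$\langle(\rho_{y_1},y_0/y_1,B_1),\ \dots,\ (\rho_{y_m},y_{m-1}/y_m,B_m),\ (\rho,y_m,B)\rangle,\tag{5.4}$$
where $m\ge0$, $x=y_0\prec y_1\prec\dots\prec y_m$, $B\subseteq A$, and for $1\le l\le m$ we have $y_l\in A$ and $B_l\subseteq A/y_l$. The segment determines $y_1,\dots,y_m$, which we call its *chain*. The extension is *direct* if $m=0$.

A segment is extended, or directly extended, block by block. We write ≤ and $\le^*$ for these relations. By (5.1) they are transitive. Let $\mathbb R_p$ be the poset of extensions of the segment $p$. We use the following immediate facts.

- $\mathbb R_{p^\frown q}\cong\mathbb R_p\times\mathbb R_q$.
- If $p^\frown q$ is a segment and the first block of $q$ has top σ, then $|\mathbb R_p|<\sigma$. Any fewer than σ direct extensions of $q$ have a common direct extension.
- By (5.3), for $F_\rho$-almost every $y$ the block $(\rho,x,A)$ can be *split at $y$*. This gives the extension $\langle(\rho_y,x/y,A/y),(\rho,y,A_{\succ y})\rangle$.

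The next two lemmas adapt standard arguments about Radin forcing; compare [8, 16].

**Lemma 5.2.**

*(a) Every sentence of the forcing language of $\mathbb R_p$ is decided by a direct extension of $p$.*

*(b) For every sentence φ of the forcing language of $\mathbb R_{p^\frown q}$, there is $q'\le^*q$ that* reduces *φ in the following sense: whenever $p'\le p$, $r\le q'$ and $p'^\frown r$ decides φ, so does $p'^\frown q'$.*

*Proof.* We first prove (a) for a single block $b=(\rho,x,A)$. The *stem* of an extension $s^\frown(\rho,y,B)$ of $b$ is the pair $(s,y)$. A stem is *good* if some extension of $b$ with that stem forces φ, and *bad* otherwise. For a stem $t=(s,y)$, let $X_t$ be the set of $z\succ y$ for which there is a good stem of the form $(s^\frown(\rho_z,y/z,E),z)$.

*Claim.* If $X_t\in U^\rho_\zeta$ for some $\zeta<o(\rho)$, then $t$ is good.

For $z\in X_t$ choose an extension
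$$q_z=s^\frown(\rho_z,y/z,E_z)^\frown(\rho,z,B_z)$$
of $b$ that forces φ. Let $E\subseteq P_\rho$ be represented by $z\mapsto E_z$ in the ultrapower by $U^\rho_\zeta$. By coherence, $E\in U^\rho_\xi$ for all ξ < ζ. Put
$$\begin{aligned}E'&=\{w\in E:E/w\in F_{\rho_w}\},\\ X&=\{z\in X_t:E/z=E_z\},\\ Y&=\{w\in P_\rho:X/w\text{ meets every member of }F_{\rho_w}\}.\end{aligned}$$
By (5.3), $E'\in U^\rho_\xi$ for ξ < ζ. By (5.2), $X\in U^\rho_\zeta$. By (5.3) applied to the complement of $X$, we have $Y\in U^\rho_\xi$ for ξ > ζ. Hence the set
$$B=\{w\in A_{\succ y}\cap(E'\cup X\cup Y):w\in B_z\text{ for all }z\in X\text{ with }z\prec w\}$$
belongs to $F_\rho$.

We show that every $r\le s^\frown(\rho,y,B)$ is compatible with some $q_z$. Consider the chain of the part of $r$ that extends $(\rho,y,B)$. We arrange that this chain contains some $z\in X$ all of whose predecessors in the chain lie in $E'$.

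- If the whole chain lies in $E'$, split the last block at some $z\in X$.
- Otherwise, let $w$ be the first member of the chain outside $E'$. If $w\in X$, take $z=w$.
- If this $w$ is not in $X$, then $w\in Y$. Split the block with top $\rho_w$ at some $z/w\in X/w$. This inserts $z$ immediately before $w$.

Now, for each member $w\preceq z$ of the chain, intersect the set in the block with top $\rho_w$ with $E/w$. This is allowed because $E/w\in F_{\rho_w}$. By (5.1), the resulting blocks between $\rho_y$ and $\rho_z$ extend $(\rho_z,y/z,E_z)$. The blocks above $\rho_z$ extend $(\rho,z,B_z)$, because $B_{\succ z}\subseteq B_z$. So we have a common extension of $r$ and $q_z$. Therefore $s^\frown(\rho,y,B)$ forces φ, proving the claim.

If the stem of $b$ is good, (a) holds for $b$. Suppose that it is bad. By the claim, $P_\rho\setminus X_t\in F_\rho$ for every bad $t$. For each $y$ there are fewer than ρ stems $(s,y)$. Hence
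$$A'=\{z\in A:z\notin X_{(s,y)}\text{ for all bad }(s,y)\text{ with }y\prec z\}\in F_\rho.$$
By induction on the length of the chain, every extension of $(\rho,x,A')$ has a bad stem. So $(\rho,x,A')$ forces ¬φ. This proves (a) for blocks.

Next, (a) for $q$ implies (b) for $p^\frown q$. For each $p'\le p$ and each $\theta\in\{\varphi,\neg\varphi\}$, directly extend $q$ to decide the sentence "some $r$ in the generic filter satisfies $p'^\frown r\Vdash\theta$". A common direct extension $q'$ of these conditions reduces φ.

Finally, suppose that (a) also holds for $p$. Directly extend $p$ to a segment $p'$ that decides "some $p''$ in the generic filter satisfies $p''^\frown q'\Vdash\varphi$". Then $p'^\frown q'$ decides φ. Both parts now follow by induction on the number of blocks. ∎

Let $\mathbb R$ be the poset of extensions of $(\Omega,\emptyset,P_\Omega)$, and let $G$ be $\mathbb R$-generic over $V$. The chains of the conditions in $G$ together form a $\prec$-increasing sequence $\langle x_\nu:\nu\in C\rangle$, indexed so that $\rho_{x_\nu}=\nu$.

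For ν < σ in $C$, put $x^\sigma_\nu=x_\nu/x_\sigma$, and let $e^\sigma_\nu:\nu^*\to\sigma^*$ be the increasing enumeration of this set. Let $e^\sigma_\sigma$ be the identity. These maps commute. If ν and σ are tops in a condition of $G$, then $e^\sigma_\nu$ is the composition of the maps $e_x$ for the links $x$ of the blocks between them.

If $p^\frown q\in G$, we write $G_p$ for the induced generic filter on $\mathbb R_p$.

**Lemma 5.3.**

*(a) $C$ is club in Ω. If $\sigma\in C$ is a limit point of $C$, then $\sigma^*$ is the increasing union of the sets $x^\sigma_\nu$. Otherwise, some condition in $G$ has a block $(\sigma,x,\emptyset)$.*

*(b) Suppose that $p^\frown q\in G$ and that $q$ begins with a block $(\sigma,x,\emptyset)$. Then for γ < σ, every subset of $V_\gamma$ in $V[G]$ lies in $V[G_p]$. Consequently, in $V[G]$ the ordinal σ is a cardinal, and every set of rank less than σ has size less than σ.*

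*(c) Ω is regular in $V[G]$.*

*Proof.* (a) If $o(\sigma)>0$, a block with top σ can be split at some $y$ containing any given ordinal below $\sigma^*$. If $o(\sigma)=0$, its set can be shrunk to ∅, after which the block has no proper extension. By density, this gives everything except the closure of $C$.

For closure, suppose that γ lies strictly between the bottom and the top of a block. The set of that block can be shrunk so that all its members $y$ have $\rho_y>\gamma$. This forces that γ is not a limit point of $C$.

(b) Every extension of $q$ begins with the same block. So by Lemma 5.2(b), for any family of fewer than σ sentences, densely many $q'\le q$ reduce all of them. Apply this to the sentences $\check u\in\dot B$ for $u\in V_\gamma$, and take such a $q'$ in the generic filter. Then
$$\dot B^G\cap V_\gamma=\{u\in V_\gamma:\exists p'\in G_p\ \ p'^\frown q'\Vdash\check u\in\dot B\}\in V[G_p].$$
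Since σ is inaccessible in $V[G_p]$, induction on rank shows that $V[G]$ and $V[G_p]$ have the same sets of rank less than σ. The last assertion follows.

(c) Suppose that $p=s_0{}^\frown(\Omega,x,A)$ forces that $\dot f:\gamma\to\Omega$ is cofinal, where γ < Ω. Shrinking $A$ by a diagonal intersection, we may assume the following: whenever $s^\frown(\Omega,y,B)\le p$ decides $\dot f(\alpha)$, so does $s^\frown(\Omega,y,A_{\succ y})$.

Let $U=U^\Omega_\zeta$ for a repeat point ζ, and let $z=j_U[\lambda]$. In the ultrapower, the image of the coherent sequence gives the same filters $F_\rho$ for all $\rho\le\Omega$. So it gives the same poset $\mathbb R_p$. By (5.2), splitting the last block of $j_U(p)$ at $z$ gives $p^\frown d$, where
$$d=(j_U(\Omega),z,j_U(A)_{\succ z}).$$
Suppose that $q=s^\frown(\Omega,y,B)\le p$ forces $\dot f(\alpha)=\beta$. Then
$$q^\frown d\le j_U\bigl(s^\frown(\Omega,y,A_{\succ y})\bigr),$$
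so $q^\frown d$ forces $j_U(\dot f)(\alpha)=\beta<\Omega$. For each α < γ, such conditions $q$ are dense below $p$. Hence $p^\frown d$ forces the range of $j_U(\dot f)$ to be contained in Ω. But $j_U(p)$ forces that range to be cofinal in $j_U(\Omega)$, a contradiction. ∎

### 5.3 The inner model

For $\sigma\in C$ and $\alpha<\sigma^*$, define the *thread*
$$T(\sigma,\alpha)=\{(\nu,\ x^\sigma_\nu\cap\alpha):\nu\in C\cap\sigma\text{ and }\alpha\in x^\sigma_\nu\}.$$
Threads are subsets of $V_\Omega$, so a bijection in $V$ codes them as sets of ordinals.

Let $\mathcal A$ be the set of all subsets of $V_\Omega$ that lie in $V[C,T_1,\dots,T_n]$ for some finitely many threads $T_1,\dots,T_n$. This set is transitive. Put
$$W=L(\mathcal A).$$
Then $W$ is an inner model of ZF that contains $C$, all threads, and every element of $V_{\Omega+1}$.

The symmetry we need comes from changing a single link. Consider two conditions of $\mathbb R$ of the form
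$$s^\frown(\rho,x,A)^\frown q\qquad\text{and}\qquad s^\frown(\rho,x',A)^\frown q,$$
where ρ < Ω and $s$ is nonempty, with last top τ. In (5.4), the link $x$ affects only the first link of an extension. So keeping the chain and all the sets, and replacing $x$ by $x'$, defines an isomorphism between the cones below these two conditions.

Let $G$ be any generic filter containing the first condition, and let $G'$ be the corresponding generic filter containing the second. Objects defined from $G'$ are marked with a prime. Clearly $V[G']=V[G]$ and $C'=C$.

**Lemma 5.4.** *We have $\mathcal A'=\mathcal A$, and $T'(\sigma,\alpha)=T(\sigma,\alpha)$ for σ ≤ τ. If $x\cap\beta=x'\cap\beta$, then also $T'(\sigma,\alpha)=T(\sigma,\alpha)$ whenever σ ≥ ρ and $\alpha\notin e^\sigma_\rho[\rho^*\setminus\beta]$.*

*Proof.* The isomorphism changes only the link of the block with bottom τ. So $(e^\sigma_\nu)'=e^\sigma_\nu$ unless ν ≤ τ < σ. Therefore threads with σ ≤ τ are unchanged, and the other threads are unchanged at indices ν > τ.

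Let σ > τ and put $e=(e^\sigma_\tau)'$, which is an element of $V$. For ν ≤ τ we have $(e^\sigma_\nu)'=e\circ e^\tau_\nu$. If $\alpha\notin\operatorname{ran}e$, the part of $T'(\sigma,\alpha)$ at indices ν ≤ τ is empty. Otherwise that part can be computed from $e$ and $T(\tau,e^{-1}(\alpha))$. So each thread of $G'$ is computed from at most two threads of $G$ and parameters in $V$. This gives $\mathcal A'\subseteq\mathcal A$, and equality follows by symmetry.

For the last assertion, let ν ≤ τ and σ ≥ ρ. Then
$$e^\sigma_\nu=e^\sigma_\rho\circ e_x\circ e^\tau_\nu,\qquad(e^\sigma_\nu)'=e^\sigma_\rho\circ e_{x'}\circ e^\tau_\nu.$$
If $\alpha\notin\operatorname{ran}e^\sigma_\rho$, then α is in the range of neither map. Otherwise $\alpha=e^\sigma_\rho(\bar\alpha)$ with $\bar\alpha<\beta$. The ranges of $e_x\circ e^\tau_\nu$ and $e_{x'}\circ e^\tau_\nu$ agree below β. Hence $x^\sigma_\nu$ and $(x^\sigma_\nu)'$ agree below α + 1. ∎

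**Lemma 5.5.** *Let $\rho<\rho'$ be consecutive elements of $C$. Every $B\subseteq V_{(\rho')^*}$ in $W$ lies in some $V[h]\subseteq V[G]$, where $h$ is $V$-generic for a poset of size less than $\rho^*$.*

*Proof.* The set $B$ is definable in $L(\mathcal A)$ from $\mathcal A$, ordinals, and finitely many members of $\mathcal A$. So there are a formula φ, a parameter $v\in V$, and finitely many threads $T_l=T(\sigma_l,\alpha_l)$ such that
$$u\in B\quad\Longleftrightarrow\quad V[G]\models\varphi(u,v,C,\mathcal A,T_1,\dots,T_n).$$
Let $\psi_u$ be the corresponding forcing sentence, with the canonical names for these parameters.

Let $\rho''$ be the next element of $C$ after $\rho'$. Choose $p^\frown q\in G$ such that:

- the last top of $p$ is ρ;
- the first two blocks of $q$ have tops $\rho'$ and $\rho''$, and have empty sets;
- every $\sigma_l$ is a top in $p^\frown q$.

There are fewer than $\rho''$ sentences $\psi_u$ with $u\in V_{(\rho')^*}$, and the block with top $\rho'$ has no proper extension. So, as in Lemma 5.3(b), we may extend $q$ within the generic filter and assume that it reduces all these sentences.

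In $V$, let $\mathbb B$ be the Boolean completion of $\mathbb R_p$, and put
$$b_u=\bigvee\{p'\le p:p'^\frown q\Vdash\psi_u\}.$$
Then $u\in B$ if and only if $b_u$ belongs to the generic filter on $\mathbb B$. It suffices to find a complete subalgebra of size less than $\rho^*$ that contains every $b_u$.

The segment $q$ determines $e^{\sigma_l}_\rho$ for each $\sigma_l\ge\rho$. Choose $\beta<\rho^*$ such that $\alpha_l\notin e^{\sigma_l}_\rho[\rho^*\setminus\beta]$ for all these $l$. Define the *type* of a condition $s^\frown(\rho,x,A)\le p$ to be $(s,x\cap\beta)$. Types belong to $V_\rho\times\mathcal P(\beta)$, so there are fewer than $\rho^*$ of them.

Call $p_1,p_2\le p$ *twins* if they have the same type and the same last set $A$. Changing the last link gives an isomorphism
$$\pi_{p_1p_2}:\mathbb B\restriction p_1\to\mathbb B\restriction p_2.$$
(If $s$ is empty, the twins are equal and this is the identity.) Let
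$$\mathbb B_0=\{b\in\mathbb B:\pi_{p_1p_2}(b\wedge p_1)=b\wedge p_2\text{ for all twins }p_1,p_2\}.$$
This is a complete subalgebra of $\mathbb B$.

Every $\sigma_l<\rho$ is a top in the common part $s$ of a pair of twins. By Lemma 5.4 and the choice of β, changing the link therefore preserves the generic extension and all the parameters of $\psi_u$. Hence $b_u\in\mathbb B_0$.

Two conditions of the same type have direct extensions that are twins. So if $b\in\mathbb B_0$, a condition below $b$ and a condition below $\neg b$ never have the same type. Now suppose that $b,b'\in\mathbb B_0$ and $b\not\le b'$. The type of a condition below $b\wedge\neg b'$ occurs below $b$, but does not occur below $b'$. Thus an element of $\mathbb B_0$ is determined by the set of types that occur below it. Since $\rho^*$ is inaccessible, $|\mathbb B_0|<\rho^*$. ∎

*Proof of Proposition 2.2.* Let δ ≤ Ω be the least limit point of $C$ that is regular in $W$. It exists by Lemma 5.3(c). Since $C\in W$, the set $C\cap\delta$ has order type δ. Enumerate it increasingly as $\langle\mu_i:1\le i<\delta\rangle$, and put
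$$\kappa_0=\omega,\qquad\kappa_i=\mu_i^*\quad(1\le i<\delta).$$
This sequence belongs to $W$. We have $\mu_i<\kappa_i<\mu_{i+1}$, so $\mu_i=\sup_{k<i}\kappa_k$ for limit $i$.

*(W1).* Given $Y\in W$ of rank less than δ, choose $\mu_{i+1}$ above its rank. By Lemma 5.3(a) and (b), $Y$ does not map onto $\mu_{i+1}$, even in $V[G]$. So it does not map onto $\kappa_{i+1}$.

*(W2).* Let $i<\delta$ be a limit. Then $\mu_i$ is singular in $W$ by the minimality of δ. Let $\alpha<\kappa_i$. By Lemma 5.3(a), the thread $T(\mu_i,\alpha)\in W$ presents α as the union of a family of sets of ordinals. This family is indexed by a subset of $\mu_i$, and each of its members has order type less than $\mu_i$. The increasing enumerations of these sets give, in $W$, a map from a subset of $\mu_i\times\mu_i$ onto α.

*(W3).* For $i>0$ this is Lemma 5.5. For $i=0$, apply Lemma 5.3(b) with $p=\langle(\mu_1,\emptyset,\emptyset)\rangle$ and $\sigma=\mu_2$. The poset $\mathbb R_p$ is trivial, so no subsets of $V_{\kappa_1}$ are added. ∎

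This completes the proof of the Main Theorem.

## 6. Questions

Dependent choice fails in our model. Under DC, a measure on an uncountable κ has a least function $\kappa\to\kappa$ that is not constant almost everywhere, and the image of the measure under that function is normal. Our large cardinal hypothesis is also much stronger than the one used in [10]. We leave two questions open.

1. Can every successor cardinal carry a normal measure? Can this hold together with DC?
2. What is the consistency strength of ZF + "every successor cardinal is measurable"?
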